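\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\sE}{\mathsf E}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\DeclareMathOperator*{\osc}{osc}

\title[Three balls inequalities for random conductances]{Three balls inequalities and a Liouville theorem for random conductances in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $\nabla\cdot a\nabla$ on the lattice of mesh $h$ in dimension $d\ge2$, with independent, uniformly elliptic conductances of H\"older continuous law. We show that smallness propagates from every set of positive density up to a correction $e^{-c/h}$, which is the optimal order. We deduce that, almost surely, a solution which is bounded on a $(1-\varepsilon)$ portion of $\Z^d$ is constant. For constant conductances this is a theorem of Buhovsky, Logunov, Malinnikova and Sodin if $d=2$, and it is false if $d\ge3$. Carleman estimates are replaced by a dimension count: a sharp drop of a solution along a large interface would determine too many of the conductances.
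\end{abstract}

\maketitle

\section{Introduction}

This article concerns quantitative unique continuation for the operator
\begin{equation}\label{eq:op}
P_hu(x):=h^{-2}\sum_{y\sim x}a(x/h,y/h)\big(u(y)-u(x)\big),\qquad x\in(h\Z)^d,\quad d\ge2,
\end{equation}
where the sum runs over nearest neighbours. The conductances $a(e)$ of the edges of $\Z^d$ are independent and identically distributed in $[\lambda,1]$, $\lambda>0$. We assume that for some $C_0$ and $\gamma\in(0,1]$
\begin{equation}\label{eq:law}
\mathbb P(a(e)\in I)\le C_0|I|^\gamma\quad\text{for every interval }I.
\end{equation}
Every law with a bounded density qualifies, and the contrast $1/\lambda$ may be large.

A solution on the lattice can vanish on a large ball, so a three balls inequality needs a correction term. For the discrete Laplacian the optimal correction is $e^{-c/h}$, see \cite{GM,LiMa}. Fern\'andez-Bertolin, Roncal, R\"uland and Stan \cite{FRRS} obtained it for magnetic Schr\"odinger operators from a discrete Carleman estimate; see \cite{BJF} for other periodic graphs and \cite{LW} for other schemes. These Carleman estimates come from a comparison with a continuous operator with regular coefficients. The coefficients of \eqref{eq:op} jump at every edge, and for $d\ge3$ unique continuation can fail already for H\"older coefficients \cite{Mi}. For periodic coefficients, homogenization is a substitute for regularity. Kenig and Zhu \cite{KZ} obtained a polynomial correction, and Armstrong, Kuusi and Smart \cite{AKS1,AKS2} reached the exponential regime by corrector expansions of arbitrarily high order. For random conductances, the regularity theory of \cite{AD} gives a correction which is a power of $h$ (Proposition \ref{prop:poly} below). We know of no published estimate with an exponentially small one.

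A closely related phenomenon was found by Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS}: a discrete harmonic function which is bounded on a large portion of $\Z^2$ is constant. This was extended to periodic planar graphs in \cite{BCG}, and related questions on percolation clusters are posed in \cite{BCD}. The proofs are planar, and the statement is false for the Laplacian on $\Z^d$ when $d\ge3$. We show that random conductances satisfy both the optimal three balls inequality and this Liouville theorem in every dimension.

\subsection{Main results}
Let $B_r$ be the set of points of $(h\Z)^d$ in the Euclidean ball of radius $r$ about the origin. The $L^2$ norms are taken on the lattice. The first result is a logarithmic convexity estimate.

\begin{thm}\label{thm:log}
For every $\delta\in(0,1)$ there are $c,C,h_0>0$ such that for $h<h_0$ the following holds with probability at least $1-\exp(-c|\log h|^{3/2})$. For all $u$ with $P_hu=0$ in $B_2$, all $S\subset B_1$ with $\#S\ge\delta\,\#B_1$ and all $\tau\in[1,c/h]$,
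\begin{equation}\label{eq:log}
\|u\|_{L^2(B_1)}\le C\big(e^{C\tau}\|u\|_{L^2(S)}+e^{-\tau}\|u\|_{L^2(B_2)}\big).
\end{equation}
\end{thm}

Both $u$ and $S$ may depend on the conductances. Optimizing in $\tau$ gives the following statement, which for $S=B_{1/2}$ is the three balls inequality.

\begin{thm}\label{thm:balls}
There is $\alpha\in(0,1)$ such that, on the same event and for the same $u$ and $S$,
\[
\|u\|_{L^2(B_1)}\le C\big(\|u\|_{L^2(S)}^\alpha\|u\|_{L^2(B_2)}^{1-\alpha}+e^{-c/h}\|u\|_{L^2(B_2)}\big).
\]
\end{thm}

The order of the correction is optimal for every choice of the conductances, see Section \ref{sec:opt}. For the next statement let $Q_R:=[-R,R)^d\cap\Z^d$.

\begin{thm}\label{thm:Liou}
There is $\varepsilon>0$ such that, almost surely, every $u:\Z^d\to\R$ with $P_1u=0$ and
\[
\limsup_{R\to\infty}\frac{\#\{x\in Q_R:|u(x)|>1\}}{\#Q_R}<\varepsilon
\]
is constant.
\end{thm}

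No growth condition is imposed on $u$.

\subsection{Main ideas}
Suppose that $u$ is small on one side of an interface and large on the other. Changing the conductance of an edge on the large side changes $u$ by a dipole field, which is visible on the small side. We show that many such dipoles can be recovered at once from the small side. If, in addition, the boundary values of $u$ are described by few parameters, then many conductances are nearly determined by few parameters. By \eqref{eq:law} this is very unlikely. Lemma \ref{lem:count} makes this precise, uniformly over all solutions. Applied at the level of single edges, it gives a Remez estimate, which is our key auxiliary result.

\begin{thm}\label{thm:Remez}
There are $c,C,\varepsilon_0>0$ such that for large $R$ the following holds with probability at least $1-e^{-cR}$. If $P_1u=0$ in $Q_R$ and $m:=\#\{x\in Q_R:|u(x)|>1\}\le\varepsilon_0R^d$, then $|u(0)|\le\exp(Cm^{1/d})$.
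\end{thm}

A non-constant $u$ as in Theorem \ref{thm:Liou} therefore grows at most like $\exp(C\varepsilon^{1/d}R)$. By Theorem \ref{thm:log} it grows at least like $e^{bR}$, with $b$ independent of $\varepsilon$. This comparison is the scheme of \cite{BLMS}. It would not survive a logarithmic loss in either estimate.

For Theorem \ref{thm:log} we apply the same lemma to cells of side about $L$, where $\tau h\approx L^{-1}\log L$. Homogenization is used only inside a cell and only with polynomial accuracy. It shows that about $(\log L)^{d-1}$ dipoles per cell can be recovered, hence about $\tau^{d-1}$ along an interface. This exceeds the number of parameters of a solution whose growth in a much larger cube is at most $e^{C\tau}$.

Varying the randomness at selected sites goes back to \cite{BK}, and it was used for unique continuation in \cite{DS}. The work closest to Theorem \ref{thm:Remez} is that of Li, Liu and Zhang \cite{LLZ} on Bernoulli Schr\"odinger operators. They find $cR^d/(\log R)^d$ sites where a solution of at most exponential growth is not exponentially small. Like them, we choose a boundary which carries few large values and enlarge the set of large values step by step. Lemma \ref{lem:width} adapts the dimension bounds of \cite{CM,LiW}, and the induction on scales follows \cite{vDK}.

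\subsection{Outline of the article}
Section \ref{sec:count} contains the counting lemma, and Section \ref{sec:Remez} the proof of Theorem \ref{thm:Remez}. In Section \ref{sec:poly} we propagate smallness with a polynomial correction, and in Section \ref{sec:exp} with an exponential one. Theorems \ref{thm:log}--\ref{thm:Liou} are derived in Section \ref{sec:proofs}. Section \ref{sec:opt} discusses optimality.

\subsection{Remarks on the notational conventions}
The constants $c,C$ depend on $d$, on the law of $a(e)$ and on the parameters fixed earlier. We work on $\Z^d$ and write $\cL:=P_1$. A function is \emph{harmonic} in $A$ if $\cL u=0$ on $A$. Solutions of $\Delta u=0$ in $\R^d$ are called \emph{classically harmonic}.

For sites, $|x|$ is the maximum norm. We put $Q_r(x):=x+Q_r$, write $\partial A$ for the outer vertex boundary, and let $\sE(A)$ be the set of edges meeting $A$. A set is \emph{$*$-connected} if it is connected by steps with $|x-y|=1$. At most $C^m$ such sets of size $m$ contain a given site.

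For a family $\cP$ of pairs of sites let $D_\cP u:=(u(y)-u(x))_{(x,y)\in\cP}$. Edges are pairs $(x,x+e_i)$, and on edges we also write $\nabla u$, so that $-\cL=\nabla^*a\nabla$. With $\|\cdot\|$ the Euclidean norm, we set
\[
D_A:=D_{\sE(A)},\qquad\|\nabla u\|_A:=\|D_Au\|,\qquad[u]_A:=(\#A)^{-1/2}\|\nabla u\|_A.
\]
For a cube $Q$ and a function $\sigma$ on $\sE(Q)$, the function $G_Q\sigma$ vanishes outside $Q$ and solves $-\cL G_Q\sigma=\nabla^*\sigma$ in $Q$. The operator $\nabla G_Q$ is symmetric, of norm at most $1/\lambda$. The events to which we apply independence are closed or semialgebraic conditions on finitely many conductances, hence measurable.

\section{Elliptic Estimates and the Counting Lemma}\label{sec:count}

We use the maximum principle, Poincar\'e's inequality and the estimates of Caccioppoli, De Giorgi and Moser. They hold for all conductances in $[\lambda,1]$, see \cite{De}. In particular, there is $\alpha_0>0$ such that for $u$ harmonic in $Q_{2r}$ and $2\le s\le r$
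\begin{equation}\label{eq:ell}
r[u]_{Q_r}+\max_{Q_r}|u|\le C\Big(r^{-d}\sum_{Q_{2r}}u^2\Big)^{1/2},\quad
\osc_{Q_r}u\le Cr[u]_{Q_{2r}},\quad
\osc_{Q_s}u\le C\Big(\frac sr\Big)^{\alpha_0}\osc_{Q_r}u.
\end{equation}
The H\"older estimate holds up to the boundary of a cube if the boundary values are Lipschitz. The first two lemmas are deterministic.

\begin{lem}\label{lem:width}
Let $M\ge C$ and $1\le t\le r$. There is a space $W$ of harmonic functions in $Q_{Mr}$ with $\dim W\le C(1+t/\log M)^{d-1}$ such that every $v$ harmonic in $Q_{Mr}$ satisfies
\[
\|\nabla(v-v_1)\|_{Q_r}\le e^{-t}\|\nabla v\|_{Q_{Mr}}\quad\text{for some }v_1\in W.
\]
\end{lem}

\begin{proof}
Let $\mathcal E_\rho(v):=\|\nabla v\|_{Q_\rho}^2$. Let $1\le\kappa\le r\le\rho$ be integers, let $s=\lceil\rho/\kappa\rceil$, and suppose $\rho+4s\le Mr$. Take a cut-off which equals one on $Q_{\rho+2s}$ and vanishes outside $Q_{\rho+3s}$. The edges on which it varies have their endpoints in at most $C\kappa^{d-1}$ disjoint cubes of side $s$ in $Q_{\rho+4s}\setminus Q_{\rho+s}$. If $v$ has the same mean on all these cubes, the inequalities of Caccioppoli and Poincar\'e give $\mathcal E_\rho(v)\le C(\mathcal E_{\rho+4s}(v)-\mathcal E_\rho(v))$.

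Thus, with $j=2\lceil C\kappa^{d-1}\rceil$, we have $\mathcal E_{\rho+4s}\ge(1+c)\mathcal E_\rho$ on a subspace of codimension at most $j/2$. Also $\mathcal E_{\rho+4s}\ge\mathcal E_\rho$ everywhere. On any $j$-dimensional space of harmonic functions modulo constants, the determinant of the form therefore grows by a factor of at least $(1+c)^{j/2}$. There is room for $\lfloor\kappa\log M/8\rfloor$ such steps between $r$ and $Mr$.

Let $\mu_1\ge\mu_2\ge\dots$ be the eigenvalues of $\mathcal E_r$ relative to $\mathcal E_{Mr}$, and let $W$ be spanned by the first $j$ eigenvectors, or by all of them if there are fewer. In the first case $\mu_j^j\le\mu_1\cdots\mu_j\le M^{-c\kappa j}$. It remains to choose $\kappa=\lceil Ct/\log M\rceil$.
\end{proof}

\begin{lem}\label{lem:dipole}
Let $x\ne y'$ be neighbours of $y$, and let $K\ge3$. Let $g$ vanish outside $Q_K(y)$ and solve $-\cL g=1_y-1_x$ in $Q_K(y)$. Then $g(y)-g(y')\ge c$ and $\osc g\le1/\lambda$, uniformly in $K$.
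\end{lem}

\begin{proof}
A Green function is largest at its pole, so $g(y)\ge0\ge g(x)$. By the maximum principle $f:=g(y)-g$ satisfies $0\le f\le f(x)$. The equation at $y$ reads $\sum_{z\sim y}a(y,z)f(z)=1$, whence $1/(2d)\le f(x)\le1/\lambda$. Where $f$ is harmonic, its value is at least $\lambda/(2d)$ times that at any neighbour. Now follow a path of length at most four from $y'$ to $x$ which avoids $y$.
\end{proof}

We turn to the probabilistic argument. Let $Q$ be a cube, $E\subset\sE(Q)$ a set of $m$ edges, and $O$ a family of at most $2m$ pairs of sites in $Q$. Call a set $\cF$ of functions on $\partial Q$ \emph{narrow} if for every choice of conductances there is a space $W$ of harmonic functions in $Q$ with the following two properties. Its dimension is at most $\gamma m/4$. Every harmonic $v$ with boundary values in $\cF$ satisfies $\|D_{E\cup O}(v-v_1)\|_\infty\le2$ for some $v_1\in W$.

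\begin{lem}[Counting lemma]\label{lem:count}
Let $\cF$ be narrow and $B,H\ge1$. Consider the event that
\begin{equation}\label{eq:inj}
\|\sigma\|\le B\|D_OG_Q\sigma\|\quad\text{for all $\sigma$ supported on }E,
\end{equation}
and that some $u$, harmonic in $Q$ with boundary values in $\cF$, satisfies $\|D_Ou\|_\infty\le2$ and $\min_E|\nabla u|\ge H$. Its probability is at most $(C(B/H)^{\gamma/4})^m$.
\end{lem}

\begin{proof}
We may assume that $\eta:=B/H$ is small. Condition on the conductances outside $E$. If the event is then non-empty, fix one configuration $a^*$ in it. Let $G^*$ and $W$ be the corresponding Green operator and space.

Let $a$ be any configuration in the event, with solution $u$. Put $\sigma:=(a^*-a)\nabla u$, which is supported on $E$. Then $u=v+G^*\sigma$, where $v$ is $a^*$-harmonic with the boundary values of $u$. Choose $v_1\in W$ for $v$. All entries of $D_OG^*\sigma+D_Ov_1$ are at most $4$ in modulus. By \eqref{eq:inj}, the map $D_OG^*$ on $\R^E$ has a left inverse of norm at most $B$. Since also $\nabla u=\nabla v+\nabla G^*\sigma$, there are linear maps $T,T':W\to\R^E$, depending only on $a^*$, with
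\[
\|\sigma-Tv_1\|+\|D_Eu-T'v_1\|\le CB\sqrt m.
\]
On at least half of the edges of $E$ both errors are at most $CB$. As $|\nabla u|\ge H$, these edges satisfy
\[
\Big|a^*(e)-a(e)-\frac{(Tv_1)(e)}{(T'v_1)(e)}\Big|\le C\eta.
\]

The position of each quotient relative to the points $i\eta$, $i\in\Z$, $|i|\le2/\eta$, is determined by the signs of $(T'v_1)(e)$ and $(Tv_1-i\eta T'v_1)(e)$. These are $n\le Cm/\eta$ linear forms in $v_1$. In dimension $j$, a family of $n\ge j$ linear forms has at most $\sum_{i\le j}2^i\binom ni\le(2en/j)^j$ sign patterns. As $\dim W\le\gamma m/4$, there are at most $C^m\eta^{-\gamma m/4}$ patterns here. A pattern and a choice of half of $E$ confine at least $m/2$ conductances to given intervals of length $C\eta$. By \eqref{eq:law} this has probability at most $C^m\eta^{\gamma m/2}$. Summing over the patterns and the at most $2^m$ subsets proves the lemma.
\end{proof}

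We shall verify \eqref{eq:inj} locally. Let $Q^i\subset Q$ be cubes with disjoint edge sets, and let $E=\bigcup E_i$ and $O=\bigcup O_i$ be disjoint unions with $E_i\subset\sE(Q^i)$. Suppose that, for each $i$ and each $\sigma$ supported on $E_i$,
\begin{equation}\label{eq:local}
-\cL z=\nabla^*\sigma\ \text{ in }Q^i\quad\Longrightarrow\quad\|\sigma\|\le B'\|D_{O_i}z\|+\tfrac\lambda2\|\nabla z\|_{Q^i}.
\end{equation}
Sum these bounds in $\ell^2$ and use $\|\nabla G_Q\|\le1/\lambda$. This gives \eqref{eq:inj} with $B=2B'$.

\section{Proof of the Remez Estimate from Theorem \ref{thm:Remez}}\label{sec:Remez}

Let $K$ and $\Lambda$ be large constants. For $u$ harmonic in $Q_R$ and integers $t\ge0$ and $R/2\le\rho<R$, put $X_t:=\{x\in Q_R:|u(x)|>\Lambda^t\}$ and
\[
V(\rho,t):=\#(X_t\cap Q_\rho),\quad I:=\#\big((X_t\setminus X_{t+1})\cap Q_{\rho+1}\big),\quad s:=\#\big((X_t\cap Q_{\rho+1})\setminus Q_{\rho-K-1}\big).
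\]
Let $\Phi(s):=s\log(C'R^{d-1}/s)$. We take $C'$ so large that $\Phi$ is increasing and $\Phi(s)\ge s$ on the range of possible values of $s$, and that $\binom{\#\partial Q_\rho}{s}\le e^{\Phi(s)}$.

\begin{lem}\label{lem:iso}
There are $K,\Lambda,C,c$ such that, for large $R$ and with probability at least $1-e^{-cR}$,
\[
V(\rho,t)^{(d-1)/d}\le C(I+\Phi(s))\quad\text{for all $u,t,\rho$ with }0\in X_t.
\]
\end{lem}

\begin{proof}
\emph{Step 1: Adjacent edges.} Let $e$ and $o$ be distinct edges at a site $y$. Suppose that $-\cL z=\nabla^*\sigma$ in $Q_K(y)$ with $\sigma$ supported on $e$. Then $z=\pm\sigma(e)g+v$, where $g$ is as in Lemma \ref{lem:dipole} and $v$ is harmonic with the boundary values of $z$. By \eqref{eq:ell} and Dirichlet's principle, $|\nabla v(o)|\le CK^{-\alpha_0}\|\nabla z\|_{Q_K(y)}$. So for a fixed large $K$, \eqref{eq:local} holds for $\{e\}$, $\{o\}$ and $Q_K(y)$ with $B'=C$.

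\emph{Step 2: The interface.} Let $X:=X_t\cap(Q_\rho\cup\partial Q_\rho)$ and $Z:=X_t\cap\partial Q_\rho$. By the maximum principle every component of $X$ meets $Z$. Let $U$ be the infinite component of $\Z^d\setminus X$, let $\Gamma:=U\cap\partial X$, and let $n:=\#\Gamma$. Each component of $\Z^d\setminus U$ is finite, has connected complement and meets $Z$. Its boundary is therefore $*$-connected \cite{Ti}, and it contains a neighbour of $Z$. The union of these boundaries is $\Gamma$. The isoperimetric inequality gives $n\ge cV(\rho,t)^{(d-1)/d}$. Moreover $n\ge R/2$, because $X$ joins $0$ to $\partial Q_\rho$. It suffices to exclude that $n>C''(I+\Phi(s))$, for a large constant $C''$.

\emph{Step 3: Counting.} Suppose that this happens. All but $2d(I+s)$ points of $\Gamma$ lie in $Q_{\rho-K}$ and have a neighbour in $X_{t+1}$. Among them choose $m\ge cn$ points $y_i$ whose cubes $Q_K(y_i)$ have disjoint edge sets. Let $e_i$ join $y_i$ to $X_{t+1}$, and let $o_i$ join $y_i$ to another point of $U$. Put $E=\{e_i\}$ and $O=\{o_i\}$.

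By Step 1, \eqref{eq:inj} holds in $Q_\rho$ with $B=C$. The function $\Lambda^{-t}u$ has differences at most $2$ on $O$ and at least $\Lambda-1$ on $E$. Its boundary values lie in $\cF:=\{f:|f|\le1\text{ off }Z\}$. This set is narrow. Indeed, let $W$ consist of the harmonic extensions of the functions supported on $Z$. The approximation follows from the maximum principle, and $\#Z\le s\le\gamma m/4$ if $C''$ is large.

Fix $\rho$ and $n$. Since $\Phi(\#Z)\le n$, there are at most $C^n$ choices of $Z$. Given $Z$, there are at most $C^n$ choices of $\Gamma$ by Step 2, and then at most $C^n$ choices of $E$ and $O$. By Lemma \ref{lem:count} the total probability is at most $C^n(C\Lambda^{-\gamma/4})^{cn}$, which is at most $e^{-n}$ if $\Lambda$ is large. We sum over $\rho$ and over $n\ge R/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Remez}]
We may assume $m\ge1$. Let $k_0$ be the least integer with $2^{k_0}>m$. For $0\le k<k_0$ put
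\[
v_k:=2^kR^{-d}\le\varepsilon_0,\qquad h_k:=\lceil Rv_k^{1/(2d)}\rceil,\qquad T_k:=\lceil A2^{k/d}\rceil,
\]
where $A$ is a large constant. Let $\rho_k:=\lceil R/2\rceil+\sum_{i<k}h_i$ and $t_k:=\sum_{k\le i<k_0}T_i$. Then $t_0\le Cm^{1/d}$ and $t_{k_0}=0$. Also $\rho_{k_0}\le R$ if $\varepsilon_0$ is small and $R$ is large.

Suppose that $|u(0)|>\Lambda^{t_0}$. We claim that $V(\rho_k,t_k)\ge2^k$ for all $k\le k_0$. This is clear for $k=0$. Assume that it holds for $k$ and fails for $k+1$. By averaging, first in $t$ and then in $\rho$, there are $t\in[t_{k+1},t_k)$ and $\rho\in[\rho_k,\rho_{k+1})$ with $I\le2^{k+1}/T_k$ and $s\le C2^k/h_k$. Since $V(\rho,t)\ge2^k$, Lemma \ref{lem:iso} gives
\[
2^{k(d-1)/d}\le C2^{k(d-1)/d}\big(A^{-1}+v_k^{1/(2d)}\log(1/v_k)\big).
\]
This is false if $A$ is large and $\varepsilon_0$ is small, which proves the claim. For $k=k_0$ the claim contradicts the definition of $m$. Hence $|u(0)|\le\Lambda^{t_0}$.
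\end{proof}

\section{Propagation of Smallness with a Polynomial Correction}\label{sec:poly}

We use the following theorem of Armstrong and Dario \cite[Theorem 2]{AD}, for $k\le2$ only. Write $\|\cdot\|_r$ for the root mean square over the ball of radius $r$ about the origin. Let $\mathcal A_k$ be the space of harmonic functions on $\Z^d$ with $\|u\|_r=o(r^{k+1})$. There are $\delta_0,s_0>0$ and a random scale $\mathcal X$, with $\mathbb P(\mathcal X>t)\le2\exp(-ct^{s_0})$, such that:
\begin{itemize}
\item[(a)] For each $u\in\mathcal A_k$ there is a classically harmonic polynomial $p$ of degree at most $k$ with $\|u-p\|_r\le Cr^{-\delta_0}\|p\|_r$ for $r\ge\mathcal X$. Every such $p$ arises from some $u\in\mathcal A_k$.
\item[(b)] If $u$ is harmonic in the ball of radius $R\ge2\mathcal X$, there is $\phi\in\mathcal A_k$ with $\|u-\phi\|_r\le C(r/R)^{k+1}\|u\|_R$ for $\mathcal X\le r\le R/2$.
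\end{itemize}
(The homogenized matrix is scalar by symmetry.) By (a) and \eqref{eq:ell}, $\mathcal A_0$ consists of the constants. Hence there is a harmonic map $\psi:\Z^d\to\R^d$ with $\|\psi-x\|_r=o(r)$, unique up to a constant. Its gradient is stationary and ergodic.

\begin{lem}\label{lem:approx}
There is $\beta_0>0$ such that for large $r$, with probability at least $1-\exp(-r^{\beta_0})$:
\begin{itemize}
\item[(i)] If $u$ is harmonic in $Q_{2r}$ and $|u|\le1$ there, then there is a classically harmonic $\bar u$ on $[-r,r]^d$ with $|\bar u|\le C$, and $|u-\bar u|\le r^{-\beta_0}$ on $Q_r$.
\item[(ii)] If $p$ is a classically harmonic polynomial and $u$ is harmonic in $Q_r$ with $u=p$ on $\partial Q_r$, then $|u-p|\le r^{1-\beta_0}\sup_{[-2r,2r]^d}|\nabla p|$ on $Q_r$.
\end{itemize}
\end{lem}

\begin{proof}
Assume that the scale $\mathcal X$, centred at any point of $Q_{2r}$, is at most $r^{1/2}$. Let $R=r^{1-\omega}$ and $\rho=r^{1-4\omega}$ with $\omega>0$ small. Put $\tilde u(z):=\rho^{-d}\sum_y\varphi((z-y)/\rho)u(y)$, where $\varphi$ is a smooth mollifier supported in the unit ball.

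Suppose that $u$ is harmonic and bounded by $1$ in $Q_{2R}(x)$. By (a) and (b) with $k=2$, on the ball of radius $2\rho$ about $x$ it is within $C(\rho/R)^3+C\rho^{-\delta_0}$, in root mean square, of a classically harmonic quadratic polynomial. For this polynomial the sum defining $\Delta\tilde u$ is a Riemann sum of a vanishing integral, with error $O(\rho^{-N})$ for all $N$. Therefore, for $|z-x|\le1$,
\[
|\Delta\tilde u(z)|\le C\rho^{-2}\big((\rho/R)^3+\rho^{-\delta_0}\big)\le Cr^{-2-\omega},\qquad|\tilde u(z)-u(x)|\le C(\rho/R)^{\alpha_0}.
\]
So on a cube of side at most $2r$ in which this applies, $\tilde u$ is within $Cr^{-\omega}$ of the classically harmonic function with the same boundary values. This proves (i).

For (ii), normalize $p(0)=0$ and $r\sup|\nabla p|=1$. Within distance $4R$ of $\partial Q_r$, the boundary H\"older estimate bounds $|u-p|$ by a power of $R/r$. Apply the preceding argument on the cube at distance $3R$ from $\partial Q_r$, and use the classical maximum principle.
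\end{proof}

The next lemma shows that a nearly affine solution has a visible gradient on almost every edge. It fails for constant conductances.

\begin{lem}\label{lem:nondeg}
For every $\delta'>0$ there are $\eta,\eta'>0$ such that the following holds with probability tending to one as $\rho\to\infty$. If $\xi$ is a unit vector and $w$ is harmonic in $Q_{2\rho}$ with $|w-\xi\cdot x|\le\eta'\rho$ there, then at most $\delta'\#Q_\rho$ edges of $\sE(Q_\rho)$ have $|\nabla w|\le\eta$.
\end{lem}

\begin{proof}
Fix $\xi$ and let $f=\xi\cdot\psi$. We first show that almost surely $\nabla f$ vanishes nowhere. Let $e=\{x,y\}$ and $o=\{y,y'\}$ be distinct edges. Resample $a(e)$ independently, and call the new objects $a'$ and $f'$. Then $f'-f$ is sublinear, and
\[
\cL(f'-f)=\pm(a-a')(e)\,\nabla f'(e)\,(1_y-1_x).
\]
A subsequential limit of $g-g(y)$ in Lemma \ref{lem:dipole}, as $K\to\infty$, is a bounded solution of $-\cL g=1_y-1_x$ with $\nabla g(o)\ne0$. Up to a constant, $f'-f$ is a multiple of it. Almost surely this multiple is non-zero if $\nabla f'(e)\ne0$. So the event $\{\nabla f(o)=0\ne\nabla f(e)\}$ almost surely does not occur for both $a$ and $a'$. These two configurations are conditionally independent and identically distributed, so the event has probability zero. As $f$ is not constant, $\nabla f$ vanishes nowhere.

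Thus the law of $\nabla\psi(e)\in\R^d$ gives no mass to any hyperplane through the origin. By compactness of the sphere, $\sup_\xi\mathbb P(|\xi\cdot\nabla\psi(e)|\le2\eta)\to0$ as $\eta\to0$. By the ergodic theorem the empirical law of $\nabla\psi$ on $\sE(Q_\rho)$ converges weakly. So for small $\eta$, almost surely for all large $\rho$ and all $\xi$, at most $\frac12\delta'\#Q_\rho$ edges have $|\xi\cdot\nabla\psi|\le2\eta$. Finally $[w-\xi\cdot\psi]_{Q_\rho}\le C\eta'+o(1)$ by \eqref{eq:ell}. For $\eta'$ small, Chebyshev's inequality concludes the proof.
\end{proof}

We call a family $\cP$ of pairs \emph{$\delta$-thick} in a finite set $A$ in either of two cases: $\cP\subset\sE(A)$ and $\#\cP\ge\delta\#A$; or $\cP=S\times S$ with $S\subset A$ and $\#S\ge\delta\#A$. We put $|u|_{\cP,r}:=\|D_\cP u\|_\infty$ in the first case and $|u|_{\cP,r}:=r^{-1}\|D_\cP u\|_\infty$ in the second. The cube $Q_r(x)$ \emph{satisfies $\sI(\delta,M,C_1,n_1)$} if
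\[
[u]_{Q_r(x)}\le e^{C_1n}|u|_{\cP,r}+e^{-n}[u]_{Q_{Mr}(x)}
\]
for all $u$ harmonic in $Q_{Mr}(x)$, all $\cP$ which are $\delta$-thick in $Q_r(x)$, and all $n\in[1,n_1]$. A radius is \emph{dyadic} if it is a power of two.

\begin{prop}\label{prop:poly}
For $\delta\in(0,1)$ there are $C_1,\beta>0$ such that, for large dyadic $r$, the cube $Q_r$ satisfies $\sI(\delta,16,C_1,\beta\log r)$ with probability at least $1-\exp(-r^\beta)$.
\end{prop}

\begin{proof}
Let $\delta'=\delta/(10d)$. Tile $Q_r$ by cubes $Q_\rho(y)$, with $\rho$ dyadic and comparable to $r^{1-\beta_0/2}$. The events of Lemma \ref{lem:nondeg} for these tiles have a bounded range of dependence. By Hoeffding's inequality, they hold for all but a fraction $\delta'$ of the tiles with probability at least $1-C\exp(-c(r/\rho)^d)$. Assume this, and assume the conclusion of Lemma \ref{lem:approx} at scale $4r$.

Normalize $r[u]_{Q_{16r}}=1$ and suppose that $r[u]_{Q_r}\ge e^{-n}$. We must show $r|u|_{\cP,r}\ge e^{-Cn}$. By \eqref{eq:ell} and Lemma \ref{lem:approx}, after subtracting a constant, $|u-\bar u|\le Cr^{-\beta_0}$ on $Q_{4r}$, where $\bar u$ is classically harmonic and bounded by $C$. For $\beta$ small, the oscillation of $\bar u$ on $[-2r,2r]^d$ is at least $ce^{-n}$.

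We use propagation of smallness from measurable sets \cite{LM}. If $f$ is classically harmonic and bounded by $1$ in $(-3,3)^d$, and $|f|\le\epsilon$ on a subset of $[-1,1]^d$ of measure $\delta'$, then $|f|\le C\epsilon^{c}$ on $[-2,2]^d$.

If $\cP=S\times S$, apply this to $\bar u-\bar u(y_0)$ with $y_0\in S$, and to the union of the unit cubes at the points of $S$. For $\beta$ small we find $y\in S$ with $|u(y)-u(y_0)|\ge e^{-Cn}$.

If $\cP$ consists of edges, apply it to a component of $r\nabla\bar u$. All but a fraction $\delta'$ of the tiles then contain a point $z\in\R^d$ with $r|\nabla\bar u(z)|\ge e^{-Cn}$. On the doubled tile, $u$ differs from an affine function with gradient $\nabla\bar u(z)$ by at most $Cr^{-\beta_0}$. For $\beta$ small this is at most $\eta'\rho|\nabla\bar u(z)|$. So Lemma \ref{lem:nondeg} applies on all but a fraction $2\delta'$ of the tiles. Fewer than $\delta\#Q_r$ edges have $r|\nabla u|\le c\eta e^{-Cn}$, and $\cP$ contains an edge which is not one of them.
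\end{proof}

Estimates on cubes pass to other domains in the usual way. We identify a subset of $\R^d$ with the set of its lattice points.

\begin{lem}\label{lem:chain}
Let $\Omega\subset\R^d$ be bounded, open and connected. Let $\cK\subset\Omega$ be compact with non-empty interior, and let $\delta>0$. There is $\delta'>0$ with the following property. Given $M$ and $C_1$, there are $\theta,C>0$ such that the following holds for large $R$ and dyadic $s\in[\theta R/2,\theta R]$. If all cubes $Q_s(y)$, $y\in R\Omega$, satisfy $\sI(\delta',M,C_1,n_1)$, then
\[
[u]_{R\cK}\le e^{Cn}|u|_{\cP,R}+e^{-n}[u]_{R\Omega},\qquad1\le n\le n_1/C,
\]
for all $u$ harmonic in $R\Omega$ and all $\cP$ which are $\delta$-thick in $R\cK$.
\end{lem}

\begin{proof}
Consider the cubes $Q_s(y)$, $y\in s\Z^d$, with $Q_{Ms}(y)\subset R\Omega$. For small $\theta$ they cover $R\cK$, and one of them contains a $\delta'$-thick part of $\cP$. Here $\delta'\le1/2$ depends only on $\delta,\cK,\Omega$. This cube is joined to every cube meeting $R\cK$ by a chain of bounded length, in which consecutive cubes $Q,Q'$ share half of their points. By Chebyshev's inequality, the edges of $\sE(Q')$ with $|\nabla u|\le C[u]_Q$ are $\frac12$-thick in $Q'$. Apply $\sI$ along the chain, with parameters $n^{(i-1)}=(C_1+1)n^{(i)}+C$ and last parameter $n+C$.
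\end{proof}

\section{Propagation of Smallness with an Exponential Correction}\label{sec:exp}

We first find many edges in a cube whose dipoles can be recovered from an adjacent cube.

\begin{lem}\label{lem:trans}
Let $\delta\in(0,1)$. There are $K,C_2,c,\beta>0$ such that for large dyadic $L$, with $k:=\lfloor c(\log L)^{d-1}\rfloor$, the following holds with probability at least $1-\exp(-L^\beta)$. Let $F$ be a $\delta$-thick set of edges in $Q_L$, and let $\cP$ be $\delta$-thick in one of the cubes $Q_L(\pm2Le_i)$. Then there are $E\subset F$ and $O\subset\cP$, with $\#E=k$ and $\#O\le2k$, for which \eqref{eq:local} holds in $Q_{KL}$ with $B'=L^{C_2}$.
\end{lem}

We then call $Q_L$ \emph{transmitting}. This property depends only on the conductances in $\sE(Q_{KL})$.

\begin{proof}
Let $K\ge8$ and $G:=G_{Q_{KL}}$. All constants are independent of $K$ until it is chosen in Step 3. For a set of edges $F$, let $T_{\cP,F}$ be the map $\sigma\mapsto D_\cP G\sigma$ on $\R^F$. A set of sites in a subscript stands for its edges. If both subscripts are sets of edges, transposition exchanges them.

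\emph{Step 1: Reduction to full sets.} Tile $Q_L$ by cubes of dyadic radius $s$, where $s/L$ is a small constant. In one tile $Q=Q_s(x)$ the set $F$ is $\delta$-thick, and we replace $F$ by $F\cap\sE(Q)$. Put
\[
U:=Q_{16s}(x),\qquad\Sigma:=Q_{64s}(x)\setminus Q_{32s}(x),\qquad\Omega:=Q_{5L}(x)\setminus Q_{17s}(x).
\]
After deleting its part which meets $Q_{18s}(x)$, the family $\cP$ is $c\delta$-thick in $Q_{4L}(x)\setminus Q_{18s}(x)$. By Proposition \ref{prop:poly}, Lemma \ref{lem:chain} and a union bound, we may assume that for some $\beta'>0$
\begin{align*}
\|D_Qw\|&\le L^C\|D_Fw\|+L^{-\beta'}\|D_Uw\|&&\text{for $w$ harmonic in }U,\\
\|D_\Sigma w\|&\le L^C\|D_\cP w\|+L^{-\beta'}\|D_\Omega w\|&&\text{for $w$ harmonic in }\Omega.
\end{align*}
The first inequality says that the linear map $(L^CD_Fw,L^{-\beta'}D_Uw)\mapsto D_Qw$ is well defined and bounded, and likewise for the second. So on the respective spaces
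\[
D_Q=XD_F+ZD_U,\qquad D_\Sigma=X'D_\cP+Z'D_\Omega,
\]
with $\|X\|,\|X'\|\le2L^C$ and $\|Z\|,\|Z'\|\le2L^{-\beta'}$.

Sources on $\sE(\Omega)$ generate functions which are harmonic in $U$. Hence $T_{Q,\Omega}=XT_{F,\Omega}+O(L^{-\beta'})$, and by transposition $T_{\Omega,Q}=T_{\Omega,F}X^*+O(L^{-\beta'})$. In particular $\|T_{\Omega,F}X^*\|\le C$. Sources on $F$ generate functions which are harmonic in $\Omega$. Therefore
\begin{equation}\label{eq:factor}
\begin{split}
T_{\Sigma,Q}&=T_{\Sigma,F}X^*+O(L^{-\beta'})=X'T_{\cP,F}X^*+Z'T_{\Omega,F}X^*+O(L^{-\beta'})\\
&=X'T_{\cP,F}X^*+O(L^{-\beta'}).
\end{split}
\end{equation}

\emph{Step 2: Singular values.} Let $\kappa=\lfloor\omega\log L\rfloor$ with $\omega$ small. The classically harmonic polynomials $p$ of degree at most $\kappa$ with $p(x)=0$ form a space of dimension at least $c\kappa^{d-1}$. This fixes the constant in $k$: we require the dimension to be at least $2k$. On $x+[-256s,256s]^d$, the quantity $|p|+s|\nabla p|$ is at most $e^{C\kappa}$ times the maximum of $|p|$ on $x+[-s/4,s/4]^d$.

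Let $w$ be harmonic in $Q_{128s}(x)$ with boundary values $p$. We may assume that Lemma \ref{lem:approx}(ii) holds in this cube. For $\omega$ small, it shows together with \eqref{eq:ell} that $p\mapsto D_Qw$ is injective and that $\|\nabla w\|_\Sigma\le e^{C\kappa}\|\nabla w\|_Q$.

Put $\sigma=D_Qw$ and $z=G\sigma$. Subtract from $w$ and $z$ their means over $\Sigma$. Let $\chi$ be a cut-off which equals one on $Q_{40s}(x)$ and vanishes outside $Q_{56s}(x)$. Test the equation for $z$ with $\chi w$ and that for $w$ with $\chi z$, and subtract. With $^\circ$ denoting the average over the endpoints of an edge, Poincar\'e's inequality in $\Sigma$ gives
\[
\|\sigma\|^2=\sum_ea\,\nabla\chi\,(w^\circ\nabla z-z^\circ\nabla w)\le C\|\nabla z\|_\Sigma\|\nabla w\|_\Sigma\le Ce^{C\kappa}\|T_{\Sigma,Q}\sigma\|\,\|\sigma\|.
\]
Thus $T_{\Sigma,Q}$ has $2k$ singular values above $ce^{-C\kappa}$, which exceeds $L^{-\beta'/2}$ if $\omega$ is small. By \eqref{eq:factor}, $T:=T_{\cP,F}$ has $2k$ singular values above $L^{-C}$.

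\emph{Step 3: Selection.} Let $C_3$ be a large constant. Apply Lemma \ref{lem:width} to $Q_{4L}\subset Q_{KL}$, with $t$ a large multiple of $\log L$. If $K$ is large in terms of $C_3$, we obtain a space $W'\subset\R^\cP$ with $\dim W'\le k$ and
\[
\operatorname{dist}(D_\cP v,W')\le L^{-C_3}\|\nabla v\|_{Q_{KL}}\quad\text{for $v$ harmonic in }Q_{KL}.
\]
Let $\Pi$ be the orthogonal projection onto $(W')^\perp$. Then $\Pi T$ has $k$ singular values above $L^{-C}$.

Among finitely many vectors, choose a basis of their span with maximal volume. By Cramer's rule, each of the vectors is a combination of this basis with coefficients in $[-1,1]$. Apply this to the columns of $\Pi T$, projected onto its $k$ leading singular directions. We obtain $E\subset F$ with $\#E=k$ and $\|\sigma\|\le L^C\|\Pi T\sigma\|$ on $\R^E$. Then apply it to the coordinate functionals on $V:=T\R^E+W'$. We obtain $O\subset\cP$ with $\#O\le2k$ and $\|y\|\le L^C\|y|_O\|$ for $y\in V$.

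If $z$ and $\sigma$ are as in \eqref{eq:local}, then $z=G\sigma+v$ with $v$ harmonic and $\|\nabla v\|_{Q_{KL}}\le C\|\nabla z\|_{Q_{KL}}$. So $D_\cP z$ is within $CL^{-C_3}\|\nabla z\|_{Q_{KL}}$ of some $y\in V$ with $\Pi y=\Pi T\sigma$. Hence
\[
\|\sigma\|\le L^{C_2}\big(\|D_Oz\|+CL^{-C_3}\|\nabla z\|_{Q_{KL}}\big),
\]
where $C_2$ does not depend on $C_3$ or $K$. We choose $C_3=C_2+1$.
\end{proof}

In order to sum over interfaces, we need a part of the interface which has few possible positions.

\begin{lem}\label{lem:interface}
For $\delta>0$ there are $c_1,C>0$ and, for each $N$, a family $\mathcal G$ of subsets of $\{1,\dots,N\}^d$ with the following properties. It has at most $C^n$ members of size $n$. If a subset $X$ of the box and its complement both have at least $\delta N^d$ points, then the boundary $\partial X$ within the box contains a member of $\mathcal G$ of size at least $c_1N^{d-1}$.
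\end{lem}

\begin{proof}
Let $\mathcal G$ consist of the non-empty sets $\Gamma$ whose number $q$ of $*$-components satisfies $q\log(eN^d/q)\le C\#\Gamma$. Choosing one point in each component and then the shapes gives the bound $C^n$.

Let $\Gamma_\alpha$ be the $*$-components of $\partial X$. Assign each edge between $X$ and its complement to the component of its outer endpoint. Two such edges on the same plaquette belong to the same component. So the part of $\nabla1_X$ assigned to $\Gamma_\alpha$ is the gradient of an integer-valued function $f_\alpha$, which we normalize to have median zero. By the isoperimetric inequality in the box, $f_\alpha$ is supported on at most $C(\#\Gamma_\alpha)^{d/(d-1)}$ points. Since $1_X-\sum f_\alpha$ is constant, the supports cover $X$ or its complement. Hence $\sum_\alpha(\#\Gamma_\alpha)^{d/(d-1)}\ge cN^d$.

If some component has at least $N^{d-1}$ points, it belongs to $\mathcal G$. Otherwise let $q_i$ count the components with size in $[2^i,2^{i+1})$, where $2^i<N^{d-1}$. The numbers $w_i=2^{-i}+2^{i/(d-1)}/N$ have bounded sum. So $q_i2^{id/(d-1)}\ge cw_iN^d$ for some $i$. It follows that $q_i2^i\ge cN^{d-1}$ and $q_i\ge c8^{-i}N^d$. The union of these $q_i$ components is the required set.
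\end{proof}

We can now compare the large and the small values of a solution of controlled growth. We write $\nu:=L^{-1}\log L$.

\begin{prop}\label{prop:single}
Let $\delta\in(0,1)$. There are a dyadic $A$ and a constant $C_*$ such that for every $K_*$ there are $M\ge16$, $L_0$ and $c>0$ with the following property. For dyadic $L\ge L_0$ and $r\ge AL$, with probability at least $1-\exp(-c\log^2r)$, the cube $Q_r$ satisfies:
\begin{itemize}
\item[($\sJ$)] Let $u$ be harmonic in $Q_{Mr}$ and $H>0$. Suppose that the edges of $\sE(Q_r)$ with $|\nabla u|\ge H$ are $\delta$-thick in $Q_r$, and that $\|\nabla u\|_{Q_{Mr}}\le He^{K_*\nu r}$. Then $\|D_\cP u\|_\infty\ge He^{-C_*\nu r}$ for every $\cP$ which is $\delta$-thick in $Q_r$.
\end{itemize}
\end{prop}

\begin{proof}
Tile $Q_r$ by $N^d$ translates of $Q_L$, called cells, where $N=r/L$. Note that $\nu r=N\log L$. We use Lemma \ref{lem:trans} with $\delta/2$ and Lemma \ref{lem:interface} with $\delta/(16d)$. Let $C_4$ be a large constant, $T=\lceil2N/c_1\rceil$ and $C_*=C_4(2/c_1+1)$. Suppose that ($\sJ$) fails for $u,H,\cP$. Put
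\[
\epsilon_t:=He^{-C_*\nu r}L^{C_4t}\le H,\qquad0\le t\le T.
\]

\emph{Step 1: A sharp interface.} A $\delta$-thick family in $Q_r$ is $\delta/2$-thick in at least a fraction $\delta/(4d)$ of the cells. If $A$ is large, we can therefore choose disjoint sets $\mathcal S,\mathcal T$ of at least $\delta N^d/(16d)$ cells each, as follows. In the cells of $\mathcal S$ the family $\cP$ is $\delta/2$-thick. In those of $\mathcal T$ the edges with $|\nabla u|\ge H$ are $\delta/2$-thick.

Let $X_t$ be the set of cells outside $\mathcal T$ which carry a $\delta/2$-thick family $\cP'$ with $\|D_{\cP'}u\|_\infty\le\epsilon_t$. These sets increase with $t$ and contain $\mathcal S$. In a cell outside $X_t$, the edges with $|\nabla u|\ge\epsilon_t$ are $\delta/2$-thick.

Choose $t<T$ with $\#(X_{t+1}\setminus X_t)\le N^d/T\le c_1N^{d-1}/2$. Take $\Gamma\in\mathcal G$ in $\partial X_t$ as in Lemma \ref{lem:interface}. At least half of its cells lie outside $X_{t+1}$. Among these select a set $\Gamma'$ of $n\ge c\#\Gamma$ cells whose $K$-fold enlargements have disjoint edge sets. Then $n\ge cN^{d-1}$, and for given $n$ there are at most $C^n$ possibilities for $\Gamma'$.

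\emph{Step 2: Counting.} Fix $\Gamma'$. By independence, the probability that at least half of its cells are not transmitting is at most $2^n\exp(-nL^\beta/2)$.

Otherwise there are $n'\ge n/2$ transmitting cells in $\Gamma'$. In each of them, apply Lemma \ref{lem:trans} to the edges with $|\nabla u|\ge\epsilon_{t+1}$ and to the family $\cP'$ of an adjacent cell of $X_t$. Let $E$ and $O$ be the unions of the resulting sets, so that $\#E=kn'$. For given cells, there are at most $L^{Ckn'}$ choices of $E$ and $O$. If $M>K$, then \eqref{eq:inj} holds in $Q_{Mr}$ with $B=2L^{C_2}$. The function $u/\epsilon_t$ has differences at most $1$ on $O$ and at least $L^{C_4}$ on $E$.

Its boundary values belong to the set $\cF$ of boundary values of functions $f$ with $\|\nabla f\|_{Q_{Mr}}\le e^{(K_*+C_*)\nu r}$. To see that $\cF$ is narrow, apply Lemma \ref{lem:width} to $Q_{2r}\subset Q_{Mr}$ with the exponent $(K_*+C_*+2)\nu r$. By Dirichlet's principle the error is at most $CL^{-2}$ in the norm $\|\nabla\cdot\|_{Q_{2r}}$. Hence it is at most $2$ on every pair in $E\cup O$. Since $kn'\ge c(\nu r)^{d-1}$, the dimension satisfies
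\[
C\Big(1+\frac{(K_*+C_*+2)\nu r}{\log(M/2)}\Big)^{d-1}\le\frac\gamma4kn'
\]
if first $M$ and then $L_0$ is large.

By Lemma \ref{lem:count}, the second alternative has probability at most
\[
2^n\max_{n'\ge n/2}\big(CL^{C+\gamma(C_2-C_4)/4}\big)^{kn'}\le2^nL^{-kn/2},
\]
provided that $C_4$ is large. This choice of $C_4$ does not depend on $K_*$ or $M$. Summing over $\Gamma'$ and $n$, and using $d\ge2$, we obtain the bound $\exp(-cN\log^2L)\le\exp(-c\log^2r)$.
\end{proof}

It remains to produce the thick set of large edges which ($\sJ$) requires. We do so by induction on the scale, around a point near which the solution grows slowly.

\begin{prop}\label{prop:exp}
For $\delta_1\in(0,1)$ there are $M_1,C_1,c>0$ such that, for large dyadic $R$, the cube $Q_R$ satisfies $\sI(\delta_1,M_1,C_1,cR)$ with probability at least $1-\exp(-c\log^{3/2}R)$.
\end{prop}

\begin{proof}
Let $\delta=4^{-d}\delta_1$, and let $A,C_*$ be as in Proposition \ref{prop:single}. Fix a dyadic $L\in[L_0,R/A]$. Put $r_0=AL$ and $\cN(x):=\|\nabla u\|_{Q_{r_0}(x)}$. If $Q_{r_0}(x)$ satisfies the estimate of Proposition \ref{prop:poly}, then
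\begin{equation}\label{eq:base}
\cN(x)\le L^{C_5}\|D_\cP u\|_\infty+L^{-\beta}\|\nabla u\|_{Q_{16r_0}(x)}
\end{equation}
for all $\cP$ which are $\delta$-thick in $Q_{r_0}(x)$. Let $C_6=\max(2C_*,C_5+1)$ and $K_*=C_6+2$, and take the corresponding integer $M$. Put $\mu=\min(1/(4M),\beta/(64A))$. The constant $L_0$ is taken large in terms of all these.

\emph{Step 1: Bad points.} Let $\rho_j=r_0^{(3/2)^j}$. Call $x$ \emph{$0$-bad} if $Q_{r_0}(x)$ fails the estimate of Proposition \ref{prop:poly}. For $j\ge1$, call $x$ \emph{$j$-bad} if within distance $\rho_j$ of $x$ there is one of the following:
\begin{itemize}
\item a point $y$ such that $Q_r(y)$ fails ($\sJ$) for some dyadic $r\in(\rho_{j-1},\rho_j]$;
\item two $(j-1)$-bad points at distance more than $\rho_{j-1}^{1.1}$ from each other.
\end{itemize}
This event depends only on the conductances within distance $2M\rho_j$ of $x$. Its probability $p_j$ therefore satisfies
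\[
p_j\le C\rho_j^{2d}p_{j-1}^2+C\rho_j^{d+1}\exp(-c\log^2\rho_{j-1}).
\]
Since $2>(3/2)^{3/2}$, induction gives $p_j\le\exp(-\log^{3/2}\rho_j)$.

Let $J$ be the largest index with $\rho_J\le R^{1/2}$, or $J=0$ if there is none. Then $\rho_J\ge R^{1/3}$. We may assume that $Q_{3R}$ contains no $J$-bad point, and that ($\sJ$) holds for $Q_r(y)$ for all $y\in Q_{3R}$ and all dyadic $r\in(\rho_J,4R]$. The excluded event has probability at most $\exp(-c\log^{3/2}R)$, also after summing over $L$.

\emph{Step 2: A good point of slow growth.} Let $u$ be harmonic in $Q_{6MR}$, and suppose that
\begin{equation}\label{eq:slow}
0<\|\nabla u\|_{Q_{6MR}}\le e^{\mu\nu R/2}\|\nabla u\|_{Q_R}.
\end{equation}
We construct points $x_J,\dots,x_0$ and rates $\mu=\mu_J\le\dots\le\mu_0\le2\mu$ such that $x_j$ is not $j$-bad and
\begin{equation}\label{eq:touch}
\cN(y)\le\cN(x_j)e^{\mu_j\nu|y-x_j|}\quad\text{for all }y\in Q_{5MR}.
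\end{equation}
Some $x_*\in Q_R$ has $\cN(x_*)\ge(r_0/R)^{d/2}\|\nabla u\|_{Q_R}\ge e^{-\mu\nu R/2}\|\nabla u\|_{Q_R}$. Let $x_J$ maximize $\cN(y)e^{-\mu\nu|y-x_*|}$ on $Q_{5MR}$. Then \eqref{eq:touch} holds and $\cN(x_J)\ge\cN(x_*)$. By \eqref{eq:slow}, $|x_J-x_*|\le R$.

Given $x_j$ with $j\ge1$, write $\rho=\rho_{j-1}$ and $b=\lceil\rho^{1.1}\rceil$, and put $\mu_{j-1}=\mu_j(1+\rho^{-0.1})$. If $x_j$ is not $(j-1)$-bad, let $x_{j-1}=x_j$. Suppose that it is. By the maximum principle, the oscillation of $u$ near $x_j$ is at most its oscillation on the connected set $\{|y-x_j|=3b\}$. So this set contains a point $y'$ with $\cN(y')\ge\rho^{-C}\cN(x_j)$. Let $x_{j-1}$ maximize $\cN(y)e^{-\mu_{j-1}\nu|y-y'|}$ on $Q_{5MR}$. Then \eqref{eq:touch} holds for $j-1$, and
\[
\rho^{-C}\cN(x_j)e^{\mu_{j-1}\nu|x_{j-1}-y'|}\le\cN(x_{j-1})\le\cN(x_j)e^{\mu_j\nu|x_{j-1}-x_j|}.
\]
As $\nu^{-1}\log\rho\le\rho$, this gives
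\[
(1+\rho^{-0.1})|x_{j-1}-y'|\le|x_{j-1}-x_j|+b/2.
\]
By the triangle inequality, $b<|x_{j-1}-x_j|\le\rho^{1.3}$. Since $x_j$ is $(j-1)$-bad but not $j$-bad, $x_{j-1}$ is not $(j-1)$-bad.

We have $|x_0-x_j|\le\rho_j$ for all $j$, and $x_0\in Q_{3R}$. Hence \eqref{eq:base} holds at $x_0$, and ($\sJ$) holds for $Q_r(x_0)$ for all dyadic $r\in(r_0,4R]$. Moreover, since $\nu R\ge\log R$,
\begin{equation}\label{eq:x0}
\cN(x_0)\ge R^{-C}\cN(x_J)\ge e^{-C\nu R}\|\nabla u\|_{Q_R}.
\end{equation}

\emph{Step 3: Induction on the scale.} By \eqref{eq:touch} and the choice of $\mu$,
\[
\|\nabla u\|_{Q_{16r_0}(x_0)}\le\tfrac12L^\beta\cN(x_0),\qquad\|\nabla u\|_{Q_{Mr}(x_0)}\le e^{\nu r}\cN(x_0)\quad\text{for dyadic }r\in[r_0,4R].
\]
We claim that for these $r$, every $\delta$-thick family $\cP$ in $Q_r(x_0)$ satisfies
\[
\|D_\cP u\|_\infty\ge H_r:=e^{-C_6\nu r}\cN(x_0).
\]
For $r=r_0$ this follows from \eqref{eq:base}. If it holds for $r$, then fewer than $\delta\#Q_r$ edges of $\sE(Q_r(x_0))$ have $|\nabla u|<H_r$. The remaining ones are $\delta$-thick in $Q_{2r}(x_0)$. Also $\|\nabla u\|_{Q_{2Mr}(x_0)}\le H_re^{K_*\nu r}$. So ($\sJ$) at scale $2r$ gives the lower bound $H_re^{-2C_*\nu r}\ge H_{2r}$, which proves the claim.

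A $\delta_1$-thick family in $Q_R$ is $\delta$-thick in $Q_{4R}(x_0)$. By the claim and \eqref{eq:x0}, whether or not \eqref{eq:slow} holds,
\[
\|\nabla u\|_{Q_R}\le e^{C\nu R}\|D_\cP u\|_\infty+e^{-\mu\nu R/2}\|\nabla u\|_{Q_{6MR}}.
\]
As $L$ varies, the exponent $\mu\nu R/2$ runs from a multiple of $\log R$ to a multiple of $R$, with consecutive ratios at most $2$. Powers of $R$ can be absorbed in $e^{C\nu R}$. Proposition \ref{prop:poly} at scale $R$ covers the exponents up to a small multiple of $\log R$. So for each $n\in[1,cR]$ one of these estimates is available with an exponent in $[n+C,Cn]$. This proves the proposition with $M_1=6M$.
\end{proof}

\section{Proofs of Theorems \ref{thm:log}, \ref{thm:balls} and \ref{thm:Liou}}\label{sec:proofs}

\subsection{Derivation of Theorem \ref{thm:balls} from Theorem \ref{thm:log}}
Let $u\not\equiv0$ in $B_2$. With $C$ as in \eqref{eq:log}, put $\alpha=1/(C+1)$ and
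\[
\tau^*=\alpha\log\big(\|u\|_{L^2(B_2)}/\|u\|_{L^2(S)}\big)\in[0,\infty].
\]
If $\tau^*<1$, the two norms are comparable and the claim is trivial. If $\tau^*\in[1,c/h]$, take $\tau=\tau^*$. Both terms in \eqref{eq:log} then equal $\|u\|_{L^2(S)}^\alpha\|u\|_{L^2(B_2)}^{1-\alpha}$. If $\tau^*>c/h$, take $\tau=c/h$. The first term is then smaller than the second. \qed

\subsection{Derivation of Theorem \ref{thm:log} from Proposition \ref{prop:exp}}
Rescale to $\Z^d$, put $R=1/h$, and normalize all $L^2$ norms by $R^{-d/2}$. By Chebyshev's inequality, $|u|\le C\|u\|_{L^2(S)}$ on a set $S'$ which contains half of $S$. Let $\cK$ be the closed ball of radius $5/4$ and $\Omega$ the open ball of radius $3/2$. By Proposition \ref{prop:exp} and a union bound, Lemma \ref{lem:chain} applies with $n_1=cR$ and with the required probability. For $\cP=S'\times S'$ and $1\le\tau\le cR$ it gives
\[
R[u]_{R\cK}\le Ce^{C\tau}\|u\|_{L^2(S)}+e^{-\tau}R[u]_{R\Omega}.
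\]
Caccioppoli's inequality bounds $R[u]_{R\Omega}$ by $C\|u\|_{L^2(B_2)}$. Poincar\'e's inequality bounds $\|u\|_{L^2(B_1)}$ by $CR[u]_{R\cK}+C\max_{S'}|u|$. \qed

\subsection{Derivation of Theorem \ref{thm:Liou} from Theorems \ref{thm:log} and \ref{thm:Remez}}
Let $\theta>0$ be a small constant. By the Borel--Cantelli lemma, almost surely the following holds for all large dyadic $R$. The conclusion of Theorem \ref{thm:Remez} holds in all cubes $Q_R(x)$, $x\in Q_R$. That of Theorem \ref{thm:log}, with $\delta=1/2$, holds in all balls of radius $s=\theta R$ centred in $Q_{2R}$.

Let $u$ be a non-constant function as in Theorem \ref{thm:Liou}, and put $f(R):=\log\max_{Q_R}|u|$. By the H\"older estimate in \eqref{eq:ell}, $u$ is unbounded, so $f(R)\to\infty$. If $4^d\varepsilon\le\varepsilon_0$, Theorem \ref{thm:Remez} gives
\begin{equation}\label{eq:upper}
f(R)\le C\varepsilon^{1/d}R\quad\text{for large dyadic }R.
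\end{equation}

If $\varepsilon\le c\theta^d$, then $|u|\le1$ on half of each of the above balls. So \eqref{eq:log} and \eqref{eq:ell} give
\[
|u(x)|\le Ce^{C\tau}+Ce^{-\tau}\max_{|y-x|\le2s}|u(y)|,\qquad x\in Q_{2R},\quad1\le\tau\le cs.
\]
Suppose that $\ell:=\log|u(x)|$ exceeds a large constant, and take $\tau=\min(\ell/(2C),cs)$. We find $y$ within distance $2s$ of $x$ with $\log|u(y)|\ge\ell+c_2\min(\ell,s)$. Here $c_2>0$ does not depend on $\theta$.

Starting from a maximum point of $|u|$ in $Q_R$, we can make $\lfloor1/(2\theta)\rfloor$ such steps inside $Q_{2R}$. Fix $\theta$ so small that $(1+c_2)^{\lfloor1/(2\theta)\rfloor}\ge4$. Then
\[
f(2R)\ge\min(4f(R),\theta R)\quad\text{for large dyadic }R.
\]
So $f(R)/R$ at least doubles until it reaches $\theta/2$, and afterwards it stays at least $\theta/2$. For $\varepsilon$ small this contradicts \eqref{eq:upper}. \qed

\section{Remarks on Optimality}\label{sec:opt}

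The correction in Theorem \ref{thm:balls} cannot be improved, whatever the conductances. Let $R=1/h$ and $q=\lceil0.9R\rceil$. On the layers $\{x_1=0\}$ and $\{x_1=1\}$ of $\Z^d$, let $u$ vanish except that $u(e_1+qe_2)=1$. Solving the equation layer by layer extends $u$ to a harmonic function on $\Z^d$ with $|u(x)|\le C^{|x_1|+1}$. It is supported in $\{|x_2-q|\le|x_1|+1\}$, which for large $R$ misses the ball of radius $R/2$. After rescaling,
\[
\|u\|_{L^2(B_{1/2})}=0,\qquad\|u\|_{L^2(B_1)}\ge e^{-C/h}\|u\|_{L^2(B_2)}.
\]
This function vanishes on a set of positive density. So $\varepsilon$ in Theorem \ref{thm:Liou} cannot be taken close to one.

For $d\ge3$, some assumption on the law is necessary in Theorems \ref{thm:Liou} and \ref{thm:Remez}. If $a\equiv1$ and $b+b^{-1}=6$, then $(-1)^{x_1}b^{x_3}1_{\{x_1=x_2\}}$ is harmonic and is supported on a hyperplane; this example is from \cite{BLMS}. Our proofs use \eqref{eq:law} to outweigh the number of possible choices of edges. They do not cover non-constant laws with atoms, such as Bernoulli conductances. We have also not treated the lower order terms which are allowed in \cite{FRRS}.

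\begin{thebibliography}{BLMS}
\bibitem[AD]{AD} S. Armstrong, P. Dario, \emph{Elliptic regularity and quantitative homogenization on percolation clusters}, Comm. Pure Appl. Math. 71 (2018).
\bibitem[AKS1]{AKS1} S. Armstrong, T. Kuusi, C. Smart, \emph{Large-scale analyticity and unique continuation for periodic elliptic equations}, Comm. Pure Appl. Math. 76 (2023).
\bibitem[AKS2]{AKS2} S. Armstrong, T. Kuusi, C. Smart, \emph{Optimal unique continuation for periodic elliptic equations on large scales}, arXiv:2107.14248.
\bibitem[BCD]{BCD} A. Bou-Rabee, W. Cooperman, P. Dario, \emph{Rigidity of harmonic functions on the supercritical percolation cluster}, arXiv:2303.04736.
\bibitem[BCG]{BCG} A. Bou-Rabee, W. Cooperman, S. Ganguly, \emph{Unique continuation on planar graphs}, arXiv:2309.13728.
\bibitem[BK]{BK} J. Bourgain, C. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. 161 (2005).
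\bibitem[BJF]{BJF} Y. Bourroux, P. Jaming, A. Fern\'andez-Bertolin, \emph{On the three balls inequality for discrete Schr\"odinger operators on certain periodic graphs}, arXiv:2503.14038.
\bibitem[BLMS]{BLMS} L. Buhovsky, A. Logunov, E. Malinnikova, M. Sodin, \emph{A discrete harmonic function bounded on a large portion of $\Z^2$ is constant}, Duke Math. J. 171 (2022).
\bibitem[CM]{CM} T. Colding, W. Minicozzi, \emph{Weyl type bounds for harmonic functions}, Invent. Math. 131 (1998).
\bibitem[De]{De} T. Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana 15 (1999).
\bibitem[DS]{DS} J. Ding, C. Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. 219 (2020).
\bibitem[vDK]{vDK} H. von Dreifus, A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. 124 (1989).
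\bibitem[FRRS]{FRRS} A. Fern\'andez-Bertolin, L. Roncal, A. R\"uland, D. Stan, \emph{Discrete Carleman estimates and three balls inequalities}, Calc. Var. Partial Differential Equations 60 (2021).
\bibitem[GM]{GM} M. Guadie, E. Malinnikova, \emph{On three balls theorem for discrete harmonic functions}, Comput. Methods Funct. Theory 14 (2014).
\bibitem[KZ]{KZ} C. Kenig, J. Zhu, \emph{Propagation of smallness in elliptic periodic homogenization}, arXiv:1912.06720.
\bibitem[LLZ]{LLZ} L. Li, S. Liu, L. Zhang, \emph{Localization near the edge for the lattice Anderson--Bernoulli model in general dimension}, arXiv:2609.30209.
\bibitem[LiW]{LiW} P. Li, J. Wang, \emph{Counting dimensions of $L$-harmonic functions}, Ann. of Math. 152 (2000).
\bibitem[LiMa]{LiMa} G. Lippner, D. Mangoubi, \emph{Harmonic functions on the lattice: absolute monotonicity and propagation of smallness}, Duke Math. J. 164 (2015).
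\bibitem[LM]{LM} A. Logunov, E. Malinnikova, \emph{Quantitative propagation of smallness for solutions of elliptic equations}, Proceedings of the ICM 2018, arXiv:1711.10076.
\bibitem[LW]{LW} Q. L\"u, Y. Wang, \emph{A transfer principle for elliptic Carleman estimates: application to discrete Calder\'on stability}, arXiv:2610.39750.
\bibitem[Mi]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).
\bibitem[Ti]{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013).
\end{thebibliography}

\end{document}
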